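\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}

\title{Polynomial-Factor NP-Hardness of Norm Maximization over Polytopes with Applications to Bilevel Linear Programs under Moment Ambiguity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how well a pessimistic bilevel linear program can be approximated in polynomial time when its uncertainty is described by a mean, a covariance, and a support. We show that it is NP-hard to approximate within a factor $N^\delta$, where $N$ is the input length and $\delta>0$ is an absolute constant. This holds even if both players share a nonnegative, positively homogeneous cost and only the right-hand side is uncertain. The result follows from a gap theorem for linear inequalities: it is NP-hard to distinguish a polytope containing a point whose designated coordinates all equal $\pm1$ from a polytope in which these coordinates have mean square at most $N^{-\delta}$ at every point. In particular, maximizing the Euclidean norm over a polytope, and hence quadratic programming, is NP-hard to approximate within a polynomial factor. Earlier hardness factors, going back to Bellare and Rogaway and to Feige and Lov\'asz, were subpolynomial. The reduction is deterministic and does not use the sliding scale conjecture. It runs a proof system with geometrically shrinking rounds on a sliding window of random bits, inside a disjunctive linear program.
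\end{abstract}

\section{Introduction}

In a bilevel program under uncertainty, a leader commits to a decision $x\in\mathcal X\subseteq\{0,1\}^d$ and a random vector $\xi\in\R^k$ is revealed. A follower then picks a response from
\[
\Omega(x,\xi):=\operatorname*{argmin}_y\{c(\xi)^\top y:\ Ay\le b_x(\xi)\}.
\]
A cautious leader guards against an unfavorable choice from this set, and against every distribution in an ambiguity set $\cD$. This gives the pessimistic distributionally robust bilevel program (DRBP) of Goyal, Zhang, and He (2022):
\begin{equation}\label{eq:drbp}
\min_{x\in\mathcal X}\ w^\top x+Z(x),\qquad
Z(x):=\sup_{F\in\cD}\E_F\Big[\max_{y\in\Omega(x,\xi)}v(\xi)^\top y\Big].
\end{equation}

Goyal et al.\ approximate \eqref{eq:drbp} in two steps. They restrict the recourse to linear decision rules, which leaves a quadratic maximization over a polytope. They then replace that maximization by a semidefinite program. The error is measured numerically, and no a priori bound is given. It is natural to ask whether richer decision rules, tighter conic approximations, or any other efficient method could guarantee a moderate error, such as a polylogarithmic factor.

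We show that none can, unless $\mathrm P=\mathrm{NP}$. The work lies in the underlying problem of maximizing a convex quadratic function over a polytope. Its approximability has been studied since the early 1990s, with polynomial upper bounds and subpolynomial lower bounds. We prove a polynomial lower bound.

\subsection{Assumptions and Ambiguity Sets}

All data are rational, and $N$ denotes the encoding length of an instance. An algorithm approximates a value $Z\ge0$ within a factor $\Gamma$ if it returns a number in $[Z,\Gamma Z]$. The letter $\delta$ denotes a positive absolute constant, which may differ between statements.

\begin{assumption}[Linearity]
The vectors $c(\xi)$ and $v(\xi)$ are affine in $\xi$, and $b_x(\xi)=B_x\xi+b_{x0}$ with $B_x$ and $b_{x0}$ affine in $x$.
\end{assumption}

\begin{definition}[Delage and Ye, 2010]
For a polyhedron $\cS$, the ambiguity set $\cD_M(\cS,\mu_0,\Sigma_0,\gamma_1,\gamma_2)$ consists of the distributions $F$ on $\cS$ with
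\[
(\E_F[\xi]-\mu_0)^\top\Sigma_0^{-1}(\E_F[\xi]-\mu_0)\le\gamma_1,\qquad
\E_F[(\xi-\mu_0)(\xi-\mu_0)^\top]\preceq\gamma_2\Sigma_0 .
\]
\end{definition}

Approximation factors say little if a constant may be subtracted from the objective. We therefore prove hardness for nonnegative homogeneous costs, for which polynomial factors are achievable.

\begin{definition}\label{def:hom}
An instance of \eqref{eq:drbp} is \emph{homogeneous} if $c(\xi)=v(\xi)=c$ is constant, $b_{x0}=0$, and
\[
Q_x(\xi):=\min\{c^\top y:\ Ay\le B_x\xi\}
\]
is finite and nonnegative for all $x\in\mathcal X$ and $\xi\in\R^k$.
\end{definition}

In a homogeneous instance the players have no conflict, and $Z(x)=\sup_{F\in\cD}\E_F[Q_x(\xi)]$.

\subsection{Contributions}

Our results are as follows.
\begin{enumerate}
\item We prove a gap version of mixed binary feasibility (Theorem~\ref{thm:gap}). It is NP-hard to distinguish a polytope with a point whose $k$ designated coordinates $z$ lie in $\{\pm1\}^k$ from one in which $\|z\|_2^2\le N^{-\delta}k$ at every point. The proof has two parts.
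\begin{itemize}
\item Section~\ref{sec:system} gives a constraint system whose tests are chosen in rounds of geometrically decreasing length. Each round is sound against lists of answers, with an error exponentially small in its own length.
\item Section~\ref{sec:polytope} runs these tests on a sliding window of random bits. This makes the total error polynomially small while the size stays polynomial.
\end{itemize}
\item For every fixed $1\le p<\infty$, the maximum $\ell_p$ norm over a polytope given by inequalities is NP-hard to approximate within a polynomial factor (Theorem~\ref{thm:norm}). The same follows for the diameter, the circumradius, quadratic programming, and disjoint bilinear programming.
\item The DRBP is NP-hard to approximate within $N^\delta$ on homogeneous instances in which the leader has two options (Theorem~\ref{thm:drbp}). A piecewise linear rule loses at most $\sqrt k$ on these instances (Proposition~\ref{prop:rule}), so the best achievable factor is polynomial. With a random objective, the hardness persists even when a linear rule is exactly optimal (Corollary~\ref{cor:cop}).
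\end{enumerate}
Our exponent $\delta$ is small, and we do not determine its best value. The only deep result that we use without proof is the line-versus-point low-degree test (Lemma~\ref{lem:ldt}).

\section{Related Literature}

\subsection{Bilevel and Two-Stage Programs}

Goyal et al.\ (2022) reduce \eqref{eq:drbp} to a two-stage distributionally robust program and derive semidefinite and copositive formulations for linear decision rules. Bertsimas et al.\ (2010) show that two-stage linear programs with known first and second moments and an uncertain right-hand side are NP-hard to solve exactly. Their reduction starts from norm maximization, and we follow that link in Section~\ref{sec:special}.

More is known about approximation when the uncertainty ranges over a set. Bertsimas and Goyal (2012) bound the loss of affine policies by the square root of the number of constraints, up to a constant. For covering problems, Feige et al.\ (2007) prove nearly logarithmic hardness, and El Housni et al.\ (2021) give polylogarithmic guarantees for packing uncertainty sets.

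\subsection{Quadratic Maximization and Proof Systems}

Norm maximization is NP-hard already over parallelotopes (Bodlaender et al., 1990). Over general polytopes it admits no constant factor unless $\mathrm P=\mathrm{NP}$ (Brieden, 2002). Bellare and Rogaway (1995) and Feige and Lov\'asz (1992) encode the answer probabilities of two provers as the variables of a quadratic program. This excludes factors $2^{(\log N)^\epsilon}$, for some $\epsilon>0$, unless NP has quasi-polynomial algorithms. Bhattiprolu (2026) recently obtained the factor $2^{(\log N)^{1-\epsilon}}$ for quadratic maximization over the $\ell_1$ ball, assuming that NP has no randomized quasi-polynomial algorithms. Polynomial lower bounds hold for convex bodies given by an oracle (Brieden et al., 2001), but they do not apply to explicit polytopes. Polynomial NP-hardness has also been obtained recently for lattice problems; see Hair and Sahai (2026) and the references there. To our knowledge, it was not known for norm maximization over polytopes.

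A polynomial factor would follow from the two-prover form of the sliding scale conjecture of Bellare et al.\ (1993). The closest work to our Section~\ref{sec:system} is the progress on that conjecture by Dinur et al.\ (2011) and Dinur, Harsha, and Kindler (2015), who compose low-degree proof systems with themselves repeatedly. We use the same recursive plan, but let the field shrink from one round to the next. The ingredients of a round are standard: proof composition (Arora and Safra, 1998), the sum-check protocol (Lund et al., 1992), and low-degree testing (Arora and Sudan, 2003; Harsha et al., 2024). Our soundness condition adapts the round-by-round soundness of Canetti et al.\ (2019) to lists.

The linear program in Section~\ref{sec:polytope} is a repeated disjunction in the style of Balas (1998) and Lov\'asz and Schrijver (1991). Reusing random bits (Impagliazzo and Zuckerman, 1989) and cutting them into blocks of geometrically varying length (Nisan and Zuckerman, 1996) are familiar from derandomization. The new step is to slide a window of such blocks along the disjunction tree and to analyze it by the recurrence in Lemma~\ref{lem:rec}.

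\section{A Constraint System with Shrinking Rounds}\label{sec:system}

The notation of this section and the next is independent of \eqref{eq:drbp}. We reduce from the NP-complete problem of deciding whether a system $\Phi$ of at most $n$ quadratic equations in at most $n$ unknowns over $\F_2$ is solvable (Garey and Johnson, 1979). We may assume that $n$ exceeds any fixed constant. Logarithms are in base two.

\begin{definition}
A \emph{constraint system} consists of variables with finite domains and a family of \emph{tests}. Each test $\rho$ has a set of variables, called its \emph{scope}, and an explicitly given set $\cA_\rho$ of accepted assignments to its scope. A \emph{list assignment} $\cL$ gives each variable $v$ a possibly empty subset $\cL(v)$ of its domain. An assignment $\tau$ to a scope is \emph{listed} in $\cL$ if $\tau(v)\in\cL(v)$ for every $v$ in that scope.
\end{definition}

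Given an integer constant $\kappa\ge2$, put $m:=\lfloor(\log\log n)/(2\kappa)\rfloor$, and let $J$ be the least integer with $\kappa^{J-1}m\ge\log n$. Define
\begin{equation}\label{eq:scales}
m_j:=\kappa^{J-j}m,\qquad h_j:=2^{m_j},\qquad j=0,\dots,J .
\end{equation}
Then $J\ge2$ and $\log n\le m_1<\kappa\log n$.

\begin{proposition}\label{prop:system}
There are integer constants $\kappa\ge2$ and $K\ge2\kappa+2$ and a polynomial-time algorithm that maps $\Phi$ to a constraint system with one test for each
\[
\rho=(\rho_1,\dots,\rho_J),\qquad \rho_j\in\{0,1\}^{Km_j}.
\]
If $\Phi$ is solvable, then some assignment to all variables is accepted by every test. If $\Phi$ is unsolvable, then there are predicates $S_j(\rho_{\le j},\cL)$, $j=0,\dots,J$, with the following properties.
\begin{enumerate}
\item[\textup{(S1)}] A true predicate remains true when lists are enlarged.
\item[\textup{(S2)}] $S_0$ is always false, and $S_J(\rho,\cL)$ is true exactly when some $\tau\in\cA_\rho$ is listed in $\cL$.
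\item[\textup{(S3)}] If every list in $\cL$ has at most $h_j$ elements and $S_{j-1}(\rho_{<j},\cL)$ is false, then $S_j(\rho_{\le j},\cL)$ is true for at most a $1/h_j$ fraction of the strings $\rho_j$.
\end{enumerate}
\end{proposition}

Appendix~\ref{app:tools} collects the facts about polynomials that we need, and Appendix~\ref{app:system} proves the proposition.

\begin{remark}
The total error $\sum_j1/h_j$ of one test is dominated by the last round and is only inverse polylogarithmic in $n$. Independent repetition would need about $\log n/\log\log n$ tests to reach a polynomially small error, and this has superpolynomial size. We use instead that the long rounds fail far less often than the short ones.
\end{remark}

\section{A Sliding-Window Linear Program}\label{sec:polytope}

\subsection{Formulation}

Fix the system of Proposition~\ref{prop:system}. Let $\mathcal K$ be the cone over its standard linear relaxation. A vector $X\in\mathcal K$ has a coordinate $|X|$, called its \emph{mass}, a coordinate $X(v,\alpha)$ for each variable $v$ and value $\alpha$, and a coordinate $X(\rho,\tau)$ for each test $\rho$ and each $\tau\in\cA_\rho$. All coordinates are nonnegative and satisfy
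\begin{equation}\label{eq:cone}
\sum_\alpha X(v,\alpha)=|X|,\qquad
\sum_{\tau\in\cA_\rho}X(\rho,\tau)=|X|,\qquad
\sum_{\tau\in\cA_\rho:\,\tau(v)=\alpha}X(\rho,\tau)=X(v,\alpha),
\end{equation}
where the last equation is imposed for $v$ in the scope of $\rho$.

Let $\mathbb B$ be the field with $B:=2^{Km}$ elements, identified with $\{0,1\}^{Km}$. Then $\rho_j$ is a string of $\kappa^{J-j}$ symbols from $\mathbb B$. Put
\[
\ell_j:=\sum_{i=j}^J\kappa^{J-i},\qquad \ell_{J+1}:=0,\qquad W:=\ell_1,\qquad T:=2W .
\]
A test is a string of $W$ symbols, and $(\rho_j,\dots,\rho_J)$ consists of its last $\ell_j$ symbols. Since $\kappa\ge2$,
\begin{equation}\label{eq:lengths}
m_j\le m\ell_j\qquad\text{and}\qquad m(\ell_j+1)\le2m_j,\qquad j=1,\dots,J.
\end{equation}

For each test $\rho$, number the elements of $\cA_\rho$ by binary strings of a common length $O(\log n)$. Let $p_\tau$ be the polynomial over $\mathbb B$ whose coefficients are the bits of the number of $\tau$. Because $\log n<2^{2\kappa(m+1)}$ and $K\ge2\kappa+2$, distinct $\tau,\tau'\in\cA_\rho$ satisfy
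\begin{equation}\label{eq:hash}
\Pr_{r\in\mathbb B}[p_\tau(r)=p_{\tau'}(r)]\le O(\log n)/B\le2^{-m}.
\end{equation}

A \emph{history} of length $t\le T$ is a sequence $H=(r_1,o_1,\dots,r_t,o_t)$ of \emph{seeds} $r_i\in\mathbb B$ and \emph{outputs} $o_i\in\mathbb B$. If $t\ge W$, its last $W$ seeds form a test $\rho(H):=(r_{t-W+1},\dots,r_t)$. We introduce a vector $X^H\in\mathcal K$ for every history and impose
\begin{subequations}\label{eq:tree}
\begin{align}
&|X^\emptyset|\le1,\label{eq:root}\\
&X^H=\sum_{o\in\mathbb B}X^{(H,r,o)}
&&\text{for $H$ of length $t<T$ and every $r\in\mathbb B$},\label{eq:split}\\
&X^{(H,r,o)}(\rho(H),\tau)=0
&&\text{for $H$ of length $W\le t<T$, if $p_\tau(r)\ne o$}.\label{eq:branch}
\end{align}
\end{subequations}
Each step thus branches on a short fingerprint of the answer to the current test, and then moves the window by one symbol.

Write a history of length $T$ as a pair $(\mathbf r,\mathbf o)$ of bit strings in $\mathbb B^T$. The designated coordinates are
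\begin{equation}\label{eq:z}
z(\mathbf r,\mathbf s):=\sum_{\mathbf o\in\mathbb B^T}(-1)^{\langle\mathbf s,\mathbf o\rangle}\,|X^{(\mathbf r,\mathbf o)}|,\qquad \mathbf r,\mathbf s\in\mathbb B^T,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the inner product of bit strings. There are $k:=B^{2T}$ of them.

\subsection{The Gap Theorem}

For a solution of \eqref{eq:tree}, define
\[
V_t:=B^{-t}\sum_{H\text{ of length }t}|X^H|^2 .
\]
This is the probability that two independent runs with the same random seeds produce the same first $t$ outputs.

Suppose that $\Phi$ is unsolvable. If the answer to the current test is uncertain, the next output reduces $V_t$. Otherwise, for some $j$, either the last $\ell_j$ outputs were unlikely or round $j$ received an unlucky string $\rho_j$. Both cases yield a factor that is exponentially small in $\ell_j$, which pays for all of the last $\ell_j$ steps at once. The following lemma makes this precise.

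\begin{lemma}\label{lem:rec}
Let $\Phi$ be unsolvable and put $\theta:=2^{-m/2}$. Every solution of \eqref{eq:tree} with $|X^\emptyset|=1$ satisfies
\begin{equation}\label{eq:rec}
V_{t+1}\le(\theta+2^{-m})V_t+\sum_{j=1}^J\Big(\frac1{\theta h_j}+\frac1{h_j}\Big)V_{t-\ell_j},\qquad W\le t<T.
\end{equation}
Consequently, $V_T\le n^{-1/8}$.
\end{lemma}

The lemma is proved in Appendix~\ref{app:rec}. It yields our main theorem, whose proof is completed in Appendix~\ref{app:gap}.

\begin{theorem}\label{thm:gap}
There is a constant $\delta>0$ for which the following promise problem is NP-hard. The input is a polytope
\[
P=\Big\{(z,u)\in\R^k\times\R^{k'}:\ G\binom zu\le g\Big\}
\]
of encoding length $N$. The entries of $G$ and $g$ lie in $\{0,\pm1\}$, we have $0\in P\subseteq[-1,1]^{k+k'}$, and $k\ge N^\delta$ is a power of two. The two cases are:
\begin{itemize}
\item \textup{YES:} some $(z,u)\in P$ has $z\in\{\pm1\}^k$.
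\item \textup{NO:} every $(z,u)\in P$ has $\|z\|_2^2\le N^{-\delta}k$.
\end{itemize}
\end{theorem}

\begin{remark}
The theorem does not prove the sliding scale conjecture. A linear program enforces all the equations \eqref{eq:split} at once, whereas a verifier with constantly many queries could check only a few of them.
\end{remark}

\section{Inapproximability under Moment Ambiguity}

\subsection{Norm Maximization}

\begin{theorem}\label{thm:norm}
For every fixed $1\le p<\infty$ there is $\delta_p>0$ such that it is NP-hard to approximate $\max_{\xi\in\cS}\|\xi\|_p$ within a factor $N^{\delta_p}$. Here $\cS$ is a polytope that is given by linear inequalities and contains the origin in its interior.
\end{theorem}

Appendix~\ref{app:norm} gives the proof.

\begin{remark}
Since $0\in\cS$, the $\ell_p$ diameter and circumradius of $\cS$ are within a factor two of the maximum norm. Also,
\[
\max\{\xi^\top\xi':\ \xi,\xi'\in\cS\}=\max_{\xi\in\cS}\|\xi\|_2^2 .
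\]
All these values are therefore NP-hard to approximate within a polynomial factor. Bellare and Rogaway (1995) measure the error of a quadratic program relative to the difference between its maximum and its minimum. The minimum of $\|\xi\|_2^2$ on $\cS$ is zero, so even the relative error $1-N^{-\delta}$ is NP-hard to guarantee.
\end{remark}

\subsection{Uncertainty Only in the Right-Hand Side}\label{sec:special}

In this subsection we take $\cD=\cD_M([-k,k]^k,0,I,0,1)$.

\begin{theorem}\label{thm:drbp}
There is a constant $\delta>0$ such that both of the following tasks are NP-hard for homogeneous instances of \eqref{eq:drbp} with $|\mathcal X|=2$:
\begin{enumerate}
\item[\textup{(i)}] approximating $Z(x)$ within a factor $N^\delta$ for a given $x$;
\item[\textup{(ii)}] finding a decision $x$ whose total cost is at most $N^\delta$ times the optimum.
\end{enumerate}
\end{theorem}

A polynomial factor is achieved by a segregated decision rule in the sense of Chen et al.\ (2008). Write $\xi_i^\pm:=\max\{\pm\xi_i,0\}$, and let $e_i$ be the $i$th unit vector.

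\begin{proposition}\label{prop:rule}
Consider a homogeneous instance and a decision $x$. Let $y_i^\pm$ be optimal responses to $\pm e_i$, and put $U(x):=\frac12\sum_{i=1}^kc^\top(y_i^++y_i^-)$. The rule
\[
y(\xi):=\sum_{i=1}^k(\xi_i^+y_i^++\xi_i^-y_i^-)
\]
is feasible and has worst-case expected cost at most $U(x)$. Moreover, $Z(x)\le U(x)\le\sqrt k\,Z(x)$.
\end{proposition}

Both statements are proved in Appendix~\ref{app:drbp}.

\begin{remark}
The proof of Theorem~\ref{thm:drbp} works for every $\gamma_1\ge0$ and every support containing $\{\pm1\}^k$, including $\R^k$. It also works when the mean and covariance are prescribed exactly, as in Bertsimas et al.\ (2010). Goyal et al.\ (2022) additionally assume that the follower's feasible region is bounded. By Cramer's rule, we can add bounds $|y_i|\le M$ of polynomial encoding length without changing $Q_x$ on $[-k,k]^k$. The hardness thus holds under that assumption as well.
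\end{remark}

\subsection{Uncertainty in the Objective and the Right-Hand Side}

Theorem~\ref{thm:drbp} limits every efficiently computable family of decision rules. With a random objective, evaluating a given linear rule is already hard.

\begin{corollary}\label{cor:cop}
Let $c(\xi)=v(\xi)=\xi$, let the follower's constraints be $y=\xi$, and let $\cD=\cD_M(\cS,0,I,1,1)$ for a full-dimensional polytope $\cS$. It is NP-hard to approximate $Z(x)$ within a factor $N^\delta$.
\end{corollary}

The proof is in Appendix~\ref{app:norm}. Here the only feasible response is itself a linear rule, so the copositive formulation of Goyal et al.\ (2022) is exact. Unless $\mathrm P=\mathrm{NP}$, every polynomial-time inner approximation of that formulation overestimates some instances by a polynomial factor.

\section{Conclusions}

Maximizing a norm over a polytope is NP-hard to approximate within a polynomial factor. The same therefore holds for pessimistic bilevel and two-stage linear programs under moment ambiguity, even on a class where a simple decision rule loses only a polynomial factor. Better guarantees must exploit special structure in the follower's problem.

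Two questions remain open here: (1) the best exponents in Theorems~\ref{thm:norm} and~\ref{thm:drbp}, and (2) the approximability of the transportation recourse that arises in facility location, which our reduction does not produce.

\section*{References}
{\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Arora, S. and Safra, S. (1998). Probabilistic checking of proofs: A new characterization of NP. \emph{Journal of the ACM}, 45:70--122.
\item Arora, S. and Sudan, M. (2003). Improved low-degree testing and its applications. \emph{Combinatorica}, 23:365--426.
\item Balas, E. (1998). Disjunctive programming: Properties of the convex hull of feasible points. \emph{Discrete Applied Mathematics}, 89:3--44.
\item Bellare, M., Goldwasser, S., Lund, C., and Russell, A. (1993). Efficient probabilistically checkable proofs and applications to approximation. In \emph{STOC}.
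\item Bellare, M. and Rogaway, P. (1995). The complexity of approximating a nonlinear program. \emph{Mathematical Programming}, 69:429--441.
\item Bertsimas, D., Doan, X. V., Natarajan, K., and Teo, C.-P. (2010). Models for minimax stochastic linear optimization problems with risk aversion. \emph{Mathematics of Operations Research}, 35:580--602.
\item Bertsimas, D. and Goyal, V. (2012). On the power and limitations of affine policies in two-stage adaptive optimization. \emph{Mathematical Programming}, 134:491--531.
\item Bhattiprolu, V. (2026). Inapproximability of $\ell_1\to\ell_2$ subspace distortion. arXiv:2611.22531.
\item Bodlaender, H. L., Gritzmann, P., Klee, V., and van Leeuwen, J. (1990). Computational complexity of norm-maximization. \emph{Combinatorica}, 10:203--225.
\item Brieden, A. (2002). Geometric optimization problems likely not contained in APX. \emph{Discrete \& Computational Geometry}, 28:201--209.
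\item Brieden, A., Gritzmann, P., Kannan, R., Klee, V., Lov\'asz, L., and Simonovits, M. (2001). Deterministic and randomized polynomial-time approximation of radii. \emph{Mathematika}, 48:63--105.
\item Canetti, R., Chen, Y., Holmgren, J., Lombardi, A., Rothblum, G. N., Rothblum, R. D., and Wichs, D. (2019). Fiat--Shamir: From practice to theory. In \emph{STOC}.
\item Chen, X., Sim, M., Sun, P., and Zhang, J. (2008). A linear decision-based approximation approach to stochastic programming. \emph{Operations Research}, 56:344--357.
\item Delage, E. and Ye, Y. (2010). Distributionally robust optimization under moment uncertainty with application to data-driven problems. \emph{Operations Research}, 58:595--612.
\item Dinur, I., Fischer, E., Kindler, G., Raz, R., and Safra, S. (2011). PCP characterizations of NP: Toward a polynomially-small error-probability. \emph{Computational Complexity}, 20:413--504.
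\item Dinur, I., Harsha, P., and Kindler, G. (2015). Polynomially low error PCPs with polyloglog $n$ queries via modular composition. In \emph{STOC}. arXiv:1505.06362.
\item El Housni, O., Foussoul, A., and Goyal, V. (2021). LP-based approximations for disjoint bilinear and two-stage adjustable robust optimization. arXiv:2112.00868.
\item Feige, U., Jain, K., Mahdian, M., and Mirrokni, V. (2007). Robust combinatorial optimization with exponential scenarios. In \emph{IPCO}.
\item Feige, U. and Lov\'asz, L. (1992). Two-prover one-round proof systems: Their power and their problems. In \emph{STOC}.
\item Garey, M. R. and Johnson, D. S. (1979). \emph{Computers and Intractability}. Freeman.
\item Goyal, A., Zhang, Y., and He, C. (2022). Decision rule approaches for pessimistic bilevel linear programs under moment ambiguity with facility location applications. arXiv:2206.03531.
\item Hair, I. M. and Sahai, A. (2026). Polynomial-factor deterministic NP-hardness for SVP in every $\ell_p$ norm with $p>2$. arXiv:2608.14529.
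\item Harsha, P., Kumar, M., Saptharishi, R., and Sudan, M. (2024). An improved line-point low-degree test. In \emph{FOCS}. arXiv:2311.12752.
\item Hoffman, A. J. (1952). On approximate solutions of systems of linear inequalities. \emph{Journal of Research of the National Bureau of Standards}, 49:263--265.
\item Impagliazzo, R. and Zuckerman, D. (1989). How to recycle random bits. In \emph{FOCS}.
\item Lov\'asz, L. and Schrijver, A. (1991). Cones of matrices and set-functions and 0--1 optimization. \emph{SIAM Journal on Optimization}, 1:166--190.
\item Lund, C., Fortnow, L., Karloff, H., and Nisan, N. (1992). Algebraic methods for interactive proof systems. \emph{Journal of the ACM}, 39:859--868.
\item Nisan, N. and Zuckerman, D. (1996). Randomness is linear in space. \emph{Journal of Computer and System Sciences}, 52:43--52.
\end{list}}

\appendix
\section*{Appendices}

\section{Low-Degree Polynomials and Lists}\label{app:tools}

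Let $\F$ be a field with $q$ elements. Degree means total degree unless stated otherwise. Two distinct polynomials of degree at most $d$ agree on at most a $d/q$ fraction of $\F^D$. Given lists $\Lambda(u)\subseteq\F$, the \emph{agreement} of a polynomial $f$ with $\Lambda$ is the fraction of points $u$ of its domain with $f(u)\in\Lambda(u)$.

\begin{lemma}[Arora and Sudan, 2003; Harsha et al., 2024]\label{lem:ldt}
There is an integer constant $a\ge2$ with the following property. Let $D\ge2$, $d\ge1$, $0<\epsilon\le1/2$, and $q\ge(d/\epsilon)^a$. Let $f:\F^D\to\F$ be any function, and let each line $L\subset\F^D$ carry a polynomial $g_L$ of degree at most $d$. Suppose that $g_L(u)=f(u)$ with probability at least $\epsilon$ for a uniform line $L$ and a uniform point $u\in L$. Then some polynomial of degree at most $d$ equals $f$ on at least an $\epsilon^a$ fraction of $\F^D$.
\end{lemma}

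This is a weak form of the multivariate low-degree test in Section~1.2 of Harsha et al.\ (2024). That theorem holds over every finite field and gives agreement $\epsilon-\epsilon_0$ whenever $\epsilon>\epsilon_0>(d/q)^{\tau_0}$, for an absolute constant $\tau_0\in(0,1]$. To obtain the lemma, take $\epsilon_0=\epsilon/2$ and $a\ge3/\tau_0$.

The next two lemmas are list versions of standard facts.

\begin{lemma}[Johnson bound]\label{lem:johnson}
Suppose that all lists have at most $h$ elements and that $hd/q\le\beta^2/2$. Then at most $2h/\beta$ polynomials of degree at most $d$ have agreement at least $\beta$.
\end{lemma}

\begin{proof}
Suppose that there are $M\ge1$ such polynomials. For $\alpha\in\Lambda(u)$, let $\nu(u,\alpha)$ count those that take the value $\alpha$ at $u$. Then $Y:=\E_u\sum_\alpha\nu(u,\alpha)\ge M\beta$. Counting pairs of polynomials gives $\E_u\sum_\alpha\nu(u,\alpha)^2\le Y+M^2d/q$. By the Cauchy--Schwarz inequality,
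\[
Y^2\le h(Y+M^2d/q)\le hY+Y^2/2 .
\]
Hence $M\beta\le Y\le2h$.
\end{proof}

\begin{lemma}\label{lem:lines}
Fix $D\ge2$, let $h$ be sufficiently large, and let $d=Dh$ and $q=h^{40a}$. Let $\Lambda$ assign lists of at most $h$ elements to the points of $\F^D$. Let $\cF$ be the set of polynomials of degree at most $d$ that have agreement at least $h^{-6a}$ with $\Lambda$. Call a line \emph{bad} if it carries a polynomial of degree at most $d$ that has agreement at least $1/h$ with $\Lambda$ on the line and is not the restriction of a member of $\cF$. Then $|\cF|\le h^{8a}$, and at most an $h^{-2}$ fraction of the lines are bad.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:johnson} gives $|\cF|\le2h^{6a+1}\le h^{8a}$. Put
\[
\Lambda'(u):=\Lambda(u)\setminus\{f(u):f\in\cF\}.
\]
On each bad line $L$, choose a polynomial $g_L$ that shows it to be bad. On the other lines put $g_L=0$. On a bad line, the agreement of $g_L$ with $\Lambda'$ is at least $1/h-|\cF|d/q\ge1/(2h)$.

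Suppose that more than an $h^{-2}$ fraction of the lines are bad. Choose $f_0(u)$ uniformly from $\Lambda'(u)$ if this list is nonempty, and put $f_0(u):=u_1^{d+1}$ otherwise. In expectation, $g_L(u)=f_0(u)$ holds with probability at least $h^{-2}\cdot(2h)^{-1}\cdot h^{-1}\ge h^{-5}$. Fix a choice of $f_0$ that attains this bound.

Since $q\ge(dh^5)^a$, Lemma~\ref{lem:ldt} gives a polynomial $f$ of degree at most $d$ that equals $f_0$ on at least an $h^{-5a}$ fraction of the points. It equals $u_1^{d+1}$ on at most a $(d+1)/q$ fraction. So its agreement with $\Lambda'$ is at least $h^{-5a}-(d+1)/q\ge h^{-6a}$. Then $f\in\cF$, and so its agreement with $\Lambda'$ is zero. This is a contradiction.
\end{proof}

\section{Proof of Proposition~\ref{prop:system}}\label{app:system}

\subsection{Parameters and Claims}

With $a$ from Lemma~\ref{lem:ldt}, put
\[
\kappa:=10a,\qquad D:=\kappa+1,\qquad s:=2D+2=20a+4,\qquad K:=12\kappa D .
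\]
For $0\le j\le J$, let $\F_{(j)}$ be the field with $h_j^{4\kappa}=h_j^{40a}$ elements. Then $\F_{(j-1)}$ is an extension of $\F_{(j)}$ of degree $\kappa$, and we fix a basis for each extension. These fields have $n^{O(1)}$ elements and can be tabulated in polynomial time. Since $h_j\ge2^m$, we may assume that every $h_j$ exceeds any fixed constant.

As $4\kappa(\kappa+1+2D)=K$, we can read $\rho_j$ as a tuple
\[
(\zeta,\lambda,t_1,\dots,t_{2D})\in\F_{(j-1)}\times\F_{(j)}\times\F_{(j)}^{2D}.
\]

We attach a \emph{claim} of level $j$ to every prefix $\rho_{\le j}$ with $0\le j<J$. A claim consists of equations of degree at most two over $\F_{(j)}$, together with some \emph{words}. A word is a map from $\F_{(j)}$ to variables of the constraint system with domain $\F_{(j)}$. The unknowns of a claim are not variables of the constraint system.

The claim of level $0$ consists of the equations of $\Phi$ and the equation $w_i^2=w_i$ for each unknown $w_i$. It has no words, and it is solvable exactly when $\Phi$ is.

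A claim of level $j\ge1$ has $2D+1$ equations and $s$ words $\pi_0,\dots,\pi_{s-1}$. Its unknowns are the coefficients of $s$ univariate polynomials $g_0,\dots,g_{s-1}$ of degree at most $2Dh_j$. The intended value of the variable $\pi_i(t)$ is $g_i(t)$.

\subsection{Construction}

\noindent\underline{Round $j<J$.} Fix $\rho_{<j}$ and call its claim the \emph{old} claim. Write $h=h_j$, $\F=\F_{(j)}$, $q=|\F|$, and $d=Dh$. Fix a set $I\subset\F$ of $h$ elements.

Expand the old unknowns in the basis of $\F_{(j-1)}$ over $\F$. This gives at most $\kappa n$ unknowns if $j=1$, and at most $\kappa s(2Dh^\kappa+1)$ otherwise. Both numbers are at most $h^D$, since $n\le h_1$. After adding unused unknowns, we index them as $w=(w_u)_{u\in I^D}$. Every polynomial $f$ on $\F^D$ then defines an assignment $f|_{I^D}$ to the old unknowns.

Let $c=(c_i)$ be a tuple with one element of $\F_{(j-1)}$ for each old word. Append the equations $g_i^{\rm old}(\zeta)=c_i$ to the old equations, and expand all of them over $\F$. The result is a system
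\begin{equation}\label{eq:expanded}
Q_e(w)=\gamma_e(c),\qquad 0\le e<E,
\end{equation}
with $E\le h^2$. Each $Q_e$ has degree at most two and does not depend on $c$. Put
\[
Q:=\sum_e\lambda^eQ_e,\qquad \gamma:=\sum_e\lambda^e\gamma_e .
\]

Interpolating the coefficients of $Q$ gives polynomials $C_0,C_1,C_2$ on $\F^D\times\F^D$, of degree less than $h$ in each coordinate, such that for every $f$ the polynomial
\[
G_f(u,u'):=C_2(u,u')f(u)f(u')+C_1(u,u')f(u)+C_0(u,u')
\]
sums to $Q(f|_{I^D})$ over $I^{2D}$. Define the partial sums
\[
\Sigma_f(b_1,\dots,b_i):=\sum_{b_{i+1},\dots,b_{2D}\in I}G_f(b_1,\dots,b_{2D}),\qquad 0\le i\le2D .
\]
If $f$ has degree at most $d$, these have degree at most $2d$ in each coordinate.

We create the following variables, all with domain $\F$.
\begin{itemize}
\item For each $\rho_{<j}$, there is a variable $\varphi(u)$ for every $u\in\F^D$.
\item For each $(\rho_{<j},\zeta,\lambda)$, there is a variable $\psi(b_1,\dots,b_i)$ for every $0\le i\le2D$ and all $b_1,\dots,b_i\in\F$. The variable with $i=0$ is written $\psi(\emptyset)$.
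\end{itemize}

Put $u=(t_1,\dots,t_D)$ and $u'=(t_{D+1},\dots,t_{2D})$. The \emph{new} claim, attached to $\rho_{\le j}$, has the following words and degree bounds:
\begin{align*}
\pi_0(t)&=\psi(\emptyset), &&g_0\text{ is a constant},\\
\pi_i(t)&=\psi(t_1,\dots,t_{i-1},t), &&\deg g_i\le2d\quad(1\le i\le2D),\\
\pi_{2D+1}(t)&=\varphi(u+t(u'-u)), &&\deg g_{2D+1}\le d .
\end{align*}
With $t_0:=0$, its equations are
\begin{subequations}\label{eq:claim}
\begin{align}
\sum_{t\in I}g_i(t)&=g_{i-1}(t_{i-1}),\qquad 1\le i\le2D,\label{eq:sum}\\
g_{2D}(t_{2D})&=C_2(u,u')g_{2D+1}(0)g_{2D+1}(1)+C_1(u,u')g_{2D+1}(0)+C_0(u,u').\label{eq:end}
\end{align}
\end{subequations}
The \emph{condition of round $j$} is that the value of $\psi(\emptyset)$ equals $\gamma(c)$, where $c_i$ is the value of $\pi_i^{\rm old}(\zeta)$.

\medskip
\noindent\underline{Round $J$.} An assignment to the unknowns of a claim of level $J-1$ has at most
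\[
s(2Dh_{J-1}+1)\cdot4\kappa m_{J-1}\le h_{J-1}^2=2^{2\kappa m}\le\log n
\]
bits. For each $\rho_{<J}$, we create one variable $\omega$ whose domain is the set of these assignments. Only the component $\zeta$ of $\rho_J$ is used. The \emph{condition of round $J$} is that the value of $\omega$ solves the equations of the claim, and that its polynomials satisfy $g_i(\zeta)=c_i$ for all $i$, where $c_i$ is the value of $\pi_i(\zeta)$.

\medskip
\noindent\underline{The tests.} The scope of $\rho$ consists of the variables in its $J$ conditions, and $\cA_\rho$ consists of the assignments that satisfy all of them. An assignment to a scope has $O(\sum_jm_j)+\log n=O(\log n)$ bits. Tests and variables also have names of $O(\log n)$ bits. The interpolation takes time polynomial in $h_1^{2D}=n^{O(1)}$. Hence the whole system can be written down in polynomial time.

\subsection{Completeness}

Let $\Phi$ be solvable. We assign the variables round by round. We maintain for every claim a solution such that each variable $\pi_i(t)$ has the value $g_i(t)$. At level $0$, any solution of $\Phi$ will do.

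In round $j<J$, let $f$ be the polynomial of degree less than $h$ in each coordinate that interpolates the old solution on $I^D$. Its total degree is at most $d$. Give $\varphi(\cdot)$ the values $f(\cdot)$, and give $\psi(\cdot)$ the values $\Sigma_f(\cdot)$. The values along the new words are then polynomials of the allowed degrees, and they satisfy \eqref{eq:claim}. The old solution satisfies \eqref{eq:expanded} when $c_i$ is the value of $\pi_i^{\rm old}(\zeta)$. Therefore $\Sigma_f(\emptyset)=Q(f|_{I^D})=\gamma(c)$, which is the condition of round $j$.

In round $J$, give $\omega$ the solution of its claim. Every test now accepts.

\subsection{Soundness}

Let $\Phi$ be unsolvable. Given $\cL$, define pruned lists $\cL^*$ by processing the rounds $j=1,\dots,J-1$ in order. For each variable $\psi(\emptyset)$ of round $j$, keep a value only if it equals $\gamma(c)$ for some $c$ with $c_i\in\cL^*(\pi_i^{\rm old}(\zeta))$ for all $i$. All other lists are unchanged.

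The map $\cL\mapsto\cL^*$ is monotone. Moreover, if $\tau\in\cA_\rho$ is listed in $\cL$, then it is listed in $\cL^*$. Indeed, the only pruned variables in the scope of $\rho$ are the variables $\psi(\emptyset)$ of its own rounds, and their values survive by induction on the round.

For $j<J$, let $S_j(\rho_{\le j},\cL)$ state that the claim of $\rho_{\le j}$ has a solution in which every $g_i$ has agreement at least $1/h_j$ with the lists $t\mapsto\cL^*(\pi_i(t))$. Define $S_J$ as in (S2). Then (S1) and (S2) hold.

It remains to prove (S3). Fix $\rho_{<j}$ and $\cL$ such that all lists have at most $h=h_j$ elements and $S_{j-1}$ is false. Call a tuple $c$ \emph{available} if $c_i\in\cL^*(\pi_i^{\rm old}(\zeta))$ for all $i$. Because $S_{j-1}$ is false, every fixed solution of the old equations satisfies
\begin{equation}\label{eq:old}
\Pr_\zeta\big[(g_i^{\rm old}(\zeta))_i\text{ is available}\big]<1/h_{j-1}=h^{-\kappa}.
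\end{equation}
For $j=1$ this holds vacuously, as there is no solution.

\medskip
\noindent\underline{The case $j=J$.} If $S_J$ is true, then one of the at most $h$ elements of $\cL(\omega)$ is a solution for which the event in \eqref{eq:old} occurs. This has probability at most $h^{1-\kappa}\le1/h$.

\medskip
\noindent\underline{The case $j<J$.} Apply Lemma~\ref{lem:lines} to the lists of the variables $\varphi(\cdot)$. The resulting set $\cF$ does not depend on $\rho_j$, and $|\cF|\le h^{8a}$. Consider four events.
\begin{enumerate}
\item[(a)] For some $f\in\cF$ and some available $c$, the assignment $f|_{I^D}$ satisfies \eqref{eq:expanded}.

By \eqref{eq:old}, this has probability at most $h^{8a-\kappa}\le h^{-2}$.

\item[(b)] For some $f\in\cF$ and some available $c$, the assignment $f|_{I^D}$ violates \eqref{eq:expanded}, but $Q(f|_{I^D})=\gamma(c)$.

Given $\zeta$, there are at most $h^{8a+s}$ pairs $(f,c)$. For each, $\lambda$ must be a root of a nonzero polynomial of degree less than $h^2$. The probability is at most $h^{8a+s+2}/q=h^{6-12a}\le h^{-2}$.

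\item[(c)] For some $1\le i\le2D$ and some $f\in\cF$, there is a polynomial $g$ of degree at most $2d$ with three properties: it has agreement at least $1/h$ with the lists of $\pi_i$, it differs from $\Sigma_f(t_1,\dots,t_{i-1},\cdot)$, and it equals that polynomial at $t_i$.

Given $(\zeta,\lambda,t_1,\dots,t_{i-1})$, the word $\pi_i$ is fixed and $t_i$ is uniform. Lemma~\ref{lem:johnson} leaves at most $2h^2$ candidates for $g$. The probability is at most $2D\cdot h^{8a}\cdot2h^2\cdot2d/q\le h^{-2}$.

\item[(d)] Either $u=u'$, or the line through $u$ and $u'$ is bad.

By Lemma~\ref{lem:lines}, this has probability at most $q^{-D}+h^{-2}$.
\end{enumerate}
The total probability is at most $5h^{-2}\le1/h$. We show that $S_j$ is false when none of the four events occurs.

Suppose instead that $g_0,\dots,g_{2D+1}$ witness $S_j$. Since (d) does not occur, some $f\in\cF$ satisfies $g_{2D+1}(t)=f(u+t(u'-u))$ for all $t$. Equation \eqref{eq:end} then gives
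\[
g_{2D}(t_{2D})=G_f(u,u')=\Sigma_f(t_1,\dots,t_{2D}).
\]
Assume that $g_i(t_i)=\Sigma_f(t_1,\dots,t_i)$ for some $i\ge1$. Since (c) does not occur, $g_i$ is the polynomial $\Sigma_f(t_1,\dots,t_{i-1},\cdot)$. Equation \eqref{eq:sum} gives $g_{i-1}(t_{i-1})=\Sigma_f(t_1,\dots,t_{i-1})$. By downward induction,
\[
g_0=\Sigma_f(\emptyset)=Q(f|_{I^D}).
\]
The constant $g_0$ has positive agreement, so it lies in $\cL^*(\psi(\emptyset))$. By the pruning, $g_0=\gamma(c)$ for some available $c$. Thus $Q(f|_{I^D})=\gamma(c)$, so (a) or (b) occurs. This contradiction proves (S3).\qed

\section{Proof of Lemma~\ref{lem:rec}}\label{app:rec}

Generate random histories $H_0=\emptyset,H_1,\dots,H_T$ as follows. Given $H_t$, choose $r_{t+1}$ uniformly. Then choose $o_{t+1}=o$ with probability $|X^{(H_t,r_{t+1},o)}|/|X^{H_t}|$. These probabilities sum to one by \eqref{eq:split}, and only histories of positive mass occur.

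Write $X_t:=X^{H_t}$ and $M_t:=|X_t|$. A history $H$ of length $t$ has probability $B^{-t}|X^H|$, so $V_t=\E[M_t]$. By \eqref{eq:split}, we also have
\begin{equation}\label{eq:mono}
X_0\ge X_1\ge\dots\ge X_T\qquad\text{in every coordinate}.
\end{equation}

Fix $W\le t<T$ and put $\rho=\rho(H_t)$. Let $\mathcal G$ be the event that $X_t(\rho,\tau)>\theta M_t$ for some $\tau\in\cA_\rho$. This event is determined by $H_t$.

\medskip
\noindent\underline{Step 1: No answer is likely.} Given $H_t$, draw $\tau$ and $\tau'$ independently from the distribution $X_t(\rho,\cdot)/M_t$. Equations \eqref{eq:cone}, \eqref{eq:split}, and \eqref{eq:branch} give
\[
|X^{(H_t,r,o)}|=\sum_{\tau:\,p_\tau(r)=o}X_t(\rho,\tau).
\]
Therefore
\[
\E[M_{t+1}\mid H_t]=M_t\Pr_{r,\tau,\tau'}[p_\tau(r)=p_{\tau'}(r)].
\]
Outside $\mathcal G$ we have $\Pr[\tau=\tau']\le\theta$, so by \eqref{eq:hash} the right-hand side is at most $(\theta+2^{-m})M_t$. On $\mathcal G$ we use $M_{t+1}\le M_t$. Hence
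\begin{equation}\label{eq:step1}
V_{t+1}\le(\theta+2^{-m})V_t+\E[M_t\mathbf 1_{\mathcal G}].
\end{equation}

\medskip
\noindent\underline{Step 2: Some answer is likely.} Put $t_j:=t-\ell_j$, so that $\rho_j=(r_{t_j+1},\dots,r_{t_{j+1}})$. For $j=1,\dots,J$, define lists
\[
\cL_j(v):=\{\alpha:\ X_{t_i}(v,\alpha)\ge M_{t_i}/h_i\ \text{ for all }1\le i\le j\}.
\]
These lists decrease with $j$, and $|\cL_j(v)|\le h_j$ by \eqref{eq:cone}.

Let $\mathcal E_j$ be the event that $S_{j-1}(\rho_{<j},\cL_j)$ is false and $S_j(\rho_{\le j},\cL_j)$ is true. Both $\cL_j$ and $\rho_{<j}$ are determined by $H_{t_j}$, while $\rho_j$ is uniform and independent of $H_{t_j}$. So (S3) gives
\begin{equation}\label{eq:fail}
\Pr[\mathcal E_j\mid H_{t_j}]\le1/h_j .
\end{equation}

We claim that every outcome satisfies
\begin{equation}\label{eq:point}
M_t\mathbf 1_{\mathcal G}\le\sum_{j=1}^JM_{t_j}\Big(\frac1{\theta h_j}+\mathbf 1_{\mathcal E_j}\Big).
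\end{equation}
This is clear if $\mathcal G$ does not occur, or if $M_t\le M_{t_j}/(\theta h_j)$ for some $j$. Otherwise, let $\tau$ witness $\mathcal G$. For every $j$ and every $v$ in the scope of $\rho$, \eqref{eq:mono} and \eqref{eq:cone} give
\[
X_{t_j}(v,\tau(v))\ge X_t(v,\tau(v))\ge X_t(\rho,\tau)>\theta M_t>M_{t_j}/h_j .
\]
So $\tau$ is listed in $\cL_J$, and $S_J(\rho,\cL_J)$ is true.

Take the least $j\ge1$ for which $S_j(\rho_{\le j},\cL_j)$ is true. Then $S_{j-1}(\rho_{<j},\cL_j)$ is false. For $j=1$ this is (S2). For $j>1$ it follows from the minimality of $j$, the inclusion $\cL_j\subseteq\cL_{j-1}$, and (S1). Thus $\mathcal E_j$ occurs, and $M_t\le M_{t_j}$ proves \eqref{eq:point}.

Taking expectations in \eqref{eq:point} and using \eqref{eq:fail} and \eqref{eq:step1} proves \eqref{eq:rec}.

\medskip
\noindent\underline{Step 3: Solving the recurrence.} Put $\eta:=2^{-m/8}$, which is at most $1/3$ for large $n$. Since $1/\theta=h_J^{1/2}\le h_j^{1/2}$, inequality \eqref{eq:lengths} gives
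\[
\frac1{\theta h_j}+\frac1{h_j}\le2h_j^{-1/2}\le2\eta^{2(\ell_j+1)} .
\]
Also $\theta+2^{-m}\le2\eta^2$, which is the same bound with $\ell_{J+1}=0$.

We prove $V_t\le\eta^{t-W}$ by induction on $t$. For $t\le W$ it holds because $V_t\le1$. For $t\ge W$, since the $\ell_j$ are distinct nonnegative integers,
\[
V_{t+1}\le\sum_{j=1}^{J+1}2\eta^{2(\ell_j+1)}\eta^{t-\ell_j-W}
=\eta^{t+1-W}\sum_{j=1}^{J+1}2\eta^{\ell_j+1}
\le\eta^{t+1-W}\,\frac{2\eta}{1-\eta}\le\eta^{t+1-W}.
\]
Finally, $mW\ge m_1\ge\log n$ gives $V_T\le\eta^W=2^{-mW/8}\le n^{-1/8}$.\qed

\section{Proof of Theorem~\ref{thm:gap}}\label{app:gap}

Let $P$ be defined by $X^H\in\mathcal K$, \eqref{eq:tree}, and \eqref{eq:z}, with $u$ collecting the vectors $X^H$. All coefficients lie in $\{0,\pm1\}$, and $0\in P$. Every coordinate of $u$ lies in $[0,1]$. For each $\mathbf r$, the masses $|X^{(\mathbf r,\mathbf o)}|$ sum to $|X^\emptyset|\le1$, so $z\in[-1,1]^k$.

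By \eqref{eq:lengths}, $\log n\le mW\le2\kappa\log n$. Hence $k=2^{4KmW}$ satisfies $n\le k\le n^{8K\kappa}$. There are at most $2k$ histories, so $P$ can be constructed in polynomial time, and $N\le n^C$ for an integer constant $C$. Put $\delta:=1/(8C)$. Then $k\ge N^\delta$ and $n^{-1/8}\le N^{-\delta}$.

Suppose that $\Phi$ is solvable. Let $\sigma$ be an assignment accepted by all tests, and let $X^\sigma\in\mathcal K$ be its $0$--$1$ vector of mass one. Call a history \emph{honest} if its first $W$ outputs are zero and each later output is $o_{t+1}=p_\tau(r_{t+1})$. Here $\tau$ is the restriction of $\sigma$ to the scope of the test $(r_{t-W+1},\dots,r_t)$. Put $X^H=X^\sigma$ for honest histories and $X^H=0$ for all others. This satisfies \eqref{eq:tree}. For each $\mathbf r$, exactly one $\mathbf o$ makes $(\mathbf r,\mathbf o)$ honest, so $z\in\{\pm1\}^k$.

Suppose that $\Phi$ is unsolvable, and let $(z,u)\in P$. If $|X^\emptyset|=0$, then $z=0$. Otherwise we may scale the point up so that $|X^\emptyset|=1$. Parseval's identity and Lemma~\ref{lem:rec} give
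\[
\|z\|_2^2=B^T\sum_{\mathbf r,\mathbf o}|X^{(\mathbf r,\mathbf o)}|^2=kV_T\le kn^{-1/8}\le kN^{-\delta}.
\]
This proves the theorem.\qed

\section{Proofs of Theorem~\ref{thm:norm} and Corollary~\ref{cor:cop}}\label{app:norm}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Take an instance $P$ of Theorem~\ref{thm:gap} of length $N$, and put
\[
P':=\{(z,u/N):\ (z,u)\in P\}.
\]
Since $k'\le N$, the last $k'$ coordinates of a point of $P'$ have $\ell_1$ norm at most one.

Obtain $\cS$ by adding $\epsilon>0$ to the right-hand side of every inequality of $P'$. Then $\cS$ is bounded, contains $P'$, and has the origin in its interior. By the error bound of Hoffman (1952), every point of $\cS$ is within $\ell_1$ distance $\epsilon\Delta$ of $P'$, where $\Delta$ depends only on the constraint matrix. Cramer's rule gives $\Delta\le2^{N^{O(1)}}$. So we can choose $\epsilon$ of polynomial encoding length with $\epsilon\Delta\le1$.

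In the YES case, the maximum $\ell_p$ norm on $\cS$ is at least $k^{1/p}$. In the NO case, every point of $P$ satisfies
\[
\|z\|_p^p\le\|z\|_1\le\sqrt k\,\|z\|_2\le kN^{-\delta/2}.
\]
Since $kN^{-\delta/2}\ge1$, the maximum on $\cS$ is at most
\[
(kN^{-\delta/2})^{1/p}+2\le3k^{1/p}N^{-\delta/(2p)} .
\]
The ratio between the two cases is at least $N^{\delta/(2p)}/3$, and $\cS$ has encoding length $N^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cop}]
Divide the polytope $\cS$ above by $N+2$, so that it lies in the Euclidean unit ball. Every distribution on it then belongs to $\cD_M(\cS,0,I,1,1)$. The response $y=\xi$ costs $\|\xi\|_2^2$, so $Z(x)=\max_{\xi\in\cS}\|\xi\|_2^2$. Theorem~\ref{thm:norm} with $p=2$ applies.
\end{proof}

\section{Proofs of Theorem~\ref{thm:drbp} and Proposition~\ref{prop:rule}}\label{app:drbp}

\begin{proof}[Proof of Theorem~\ref{thm:drbp}]
Take an instance $P$ of Theorem~\ref{thm:gap} of length $N$. Let $\mathcal H\subset\{\pm1\}^k$ consist of the rows of the Sylvester--Hadamard matrix of order $k$ and their negatives. A uniform $\chi\in\mathcal H$ has mean zero and satisfies $\E[\chi\chi^\top]=I$. With $\circ$ denoting the entrywise product, define
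\[
Q(\xi):=\max_{\chi\in\mathcal H}\ \max_{(z,u)\in P}\ (\chi\circ\xi)^\top z .
\]
This is finite and nonnegative, because $P$ is bounded and contains the origin. By linear programming duality,
\begin{equation}\label{eq:follower}
Q(\xi)=\min_{y_0,(y_\chi)}\Big\{y_0:\ y_0\ge g^\top y_\chi,\ \ G^\top y_\chi=\binom{\chi\circ\xi}{0},\ \ y_\chi\ge0\quad\forall\chi\in\mathcal H\Big\}.
\end{equation}

Let $\mathcal X=\{(1,0),(0,1)\}$, and let the follower solve \eqref{eq:follower} with $x_1\xi$ in place of $\xi$. Give the leader the same second-stage objective. This is a homogeneous instance of length $N^{O(1)}$, with $Z(0,1)=0$ and $Z(1,0)=\sup_{F\in\cD}\E_F[Q(\xi)]$.

In the YES case, let $(z^*,u^*)\in P$ have $z^*\in\{\pm1\}^k$, and put $\xi=\chi\circ z^*$ for a uniform $\chi\in\mathcal H$. This vector lies in $\{\pm1\}^k$ and has mean zero and covariance $I$. It always satisfies $Q(\xi)\ge\|z^*\|_2^2=k$. Hence $Z(1,0)\ge k$.

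In the NO case, $Q(\xi)\le\sqrt k\,N^{-\delta/2}\|\xi\|_2$ for all $\xi$. Every $F\in\cD$ satisfies $\E_F\|\xi\|_2\le\sqrt k$. Hence $Z(1,0)\le kN^{-\delta/2}$. This proves (i).

For (ii), put $\Gamma:=\lfloor N^{\delta/4}\rfloor$ and $w:=(0,k/\Gamma)$. The decision $(0,1)$ has total cost $k/\Gamma$. The decision $(1,0)$ costs at least $k$ in the YES case and at most $k/\Gamma^2$ in the NO case. An algorithm with a factor below $\Gamma$ must therefore return $(0,1)$ in the YES case and $(1,0)$ in the NO case.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rule}]
We have $Ay_i^\pm\le\pm B_xe_i$. Adding these inequalities with the weights $\xi_i^\pm$ gives $Ay(\xi)\le B_x\xi$, so the rule is feasible.

Under any $F\in\cD$, the coordinate $\xi_i$ has mean zero and variance at most one. Hence $\E_F[\xi_i^+]=\E_F[\xi_i^-]\le1/2$. Since $c^\top y_i^\pm\ge0$, the expected cost of the rule is at most $U(x)$. In particular, $Z(x)\le U(x)$.

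Conversely, the uniform distribution on the $2k$ points $\pm\sqrt k\,e_i$ belongs to $\cD$. As $Q_x$ is positively homogeneous, its expected value under this distribution is $U(x)/\sqrt k$. Therefore $U(x)\le\sqrt k\,Z(x)$.
\end{proof}

\end{document}
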